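\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{{\rm II}}
\newcommand{\D}{{\rm D}}
\newcommand{\nn}{{\bf n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\proof}{\noindent {\em Proof.\ }}
\newcommand{\cvd}{\ \rule{0.5em}{0.5em}\par\smallskip}

\title{{\bf Four-dimensional spacetimes\\ isometrically embeddable in $\LL^{11}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\noindent {\small {\bf Abstract.} M\"uller and S\'anchez proved that a
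Lorentzian manifold embeds isometrically in some Minkowski spacetime
$\LL^N$ exactly when it has a steep temporal function, and that globally
hyperbolic spacetimes have one. In dimension four, their argument and
G\"unther's form of Nash's theorem give $N=20$. We show that $N=11$ is
enough for every smooth globally hyperbolic four-dimensional spacetime.
It is also enough for every orientable four-dimensional spacetime with a
steep temporal function, whether or not it is parallelizable. The
embeddings are global and $C^\infty$, and the value $11$ exceeds the best
possible one by at most a unit. Bounds in the other dimensions $n\geq3$ are also
obtained.}
\end{quote}

\section{Introduction}

Nash's theorem \cite{Na} realizes every Riemannian manifold as a
submanifold of a Euclidean space. Greene \cite{Gr} and Clarke \cite{Cl}
extended it to indefinite metrics by allowing extra timelike directions in
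the ambient space. If only one timelike direction is allowed, there are
causal obstructions. M\"uller and S\'anchez \cite{MS} showed that a
Lorentzian manifold $(M,g)$ embeds isometrically in some $\LL^N$ if and
only if it admits a {\em steep temporal function}, that is, a smooth
$\tau$ whose gradient satisfies $g(\nabla\tau,\nabla\tau)\leq-1$. They also
constructed such a function on every globally hyperbolic spacetime. Later,
Minguzzi identified this class with that of the stable spacetimes
\cite{Mi1}, and characterized the properly embeddable ones \cite{Mi2}.

All these results reduce the problem to the Riemannian one and add one
dimension to it. Put
$$ d_n=n(n+1)/2, \qquad n=\dim M . $$
With G\"unther's bound \cite{Gu} (see also \cite{PDR,G17}) one gets
$N=\max\{d_n+2n,\,d_n+n+5\}+1$, which is $20$ for $n=4$. For {\em local}
embeddings of four-dimensional spacetimes, the classical values are $10$
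in the analytic case \cite{Fr} and $14$ in the smooth case \cite{Gr}. The
value $10$ for smooth local embeddings of Riemannian four-manifolds is
very recent \cite{Lo}. In connection with the embedding approach to
gravity, Willison \cite{Wi} asked whether global embeddings require more
than $14$ dimensions. Our main result shows that they need fewer.

\begin{theorem}\label{t1}
Let $(M,g)$ be a connected $C^\infty$ Lorentzian manifold of dimension four
which is orientable or globally hyperbolic. Then the following are
equivalent:

(i) $(M,g)$ has a $C^\infty$ isometric embedding in some $\LL^N$.

(ii) $(M,g)$ has a steep temporal function.

(iii) $(M,g)$ has a $C^\infty$ isometric embedding in $\LL^{11}$.

\noindent If the embedding in (i) can be chosen proper, so can the one in (iii).
\end{theorem}

Every non-compact connected manifold has a function without critical
points, and hence a Lorentzian metric satisfying (ii). So, the theorem
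covers all non-compact orientable four-manifolds, including
non-parallelizable ones such as ${\mathbb C}P^2$ minus a point. The same
proof gives the following.

\begin{theorem}\label{t2}
Let $(M,g)$ be a connected $C^\infty$ Lorentzian manifold of dimension
$n\geq3$ with a steep temporal function. Then it has a $C^\infty$ isometric
embedding in $\LL^{d_n+2n-2}$. It has one in $\LL^{d_n+1}$ if $n=3$, if
$n=4$ and $w_2(M)=w_1(M)^2$, or if $M$ is parallelizable.
\end{theorem}

A standard count of jets, recalled in the Appendix, shows that $N\geq d_n$
is necessary in general. Therefore:

\begin{corollary}\label{c1}
The least $N$ such that every smooth four-dimensional globally hyperbolic
spacetime embeds smoothly and isometrically in $\LL^N$ is $10$ or $11$.
\end{corollary}

We do not decide between these two values.

Nash's implicit function theorem is not available here, since it requires
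free maps and, so, $N\geq14$. Instead, we start with an embedding which is
isometric up to a small $C^0$ error. We superpose on it a much finer
oscillation, which bends it strongly in all normal directions but one, and
whose effect on the metric is known in advance. The bending allows us to
remove the remaining error by an iteration. There are two global
difficulties. The wavelength must be able to decrease at an arbitrary rate
at infinity, and the oscillation must take values in a normal bundle which
may be non-trivial.

\begin{remark}\label{r1}{\em
The iteration in Section \ref{s3} follows the method used in \cite{OA} to
immerse closed surfaces in $\R^4$: approximate solution of the linearized
equation mode by mode, adjustment of the quadratic mean in the manner of
K\"all\'en \cite{Ka}, and smoothing with increasing accuracy. We prove a
version for any dimension, Lorentzian signature and variable scales.
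Equation (\ref{flat}) below is the small slope form of the isometry
equation, as in \cite{LP}. Loops of winding number zero are used to double
a frequency in Guimar\~aes' embedding of the hyperbolic plane \cite{Gm},
where flat ribbons along curves also appear. We shall nest such ribbons in
an arbitrary vector bundle, and add an oscillation in two variables which
handles the obstruction $w_2$ (Step 3 of Proposition \ref{pattern}).}
\end{remark}

Section \ref{s2} contains the conventions and the results quoted from the
literature. In Section \ref{s3} we correct almost isometric immersions. The
oscillations are built in Section \ref{s4}, and both theorems are proved in
Section \ref{s5}. The Appendix discusses optimality.

\section{Preliminaries}\label{s2}

Manifolds are connected and without boundary, {\em smooth} means
$C^\infty$, and {\em open} means non-compact. We write $\la\cdot,\cdot\ra$
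for the product of $\LL^N$, so that a map $f$ induces the tensor
$\la df,df\ra$. If this tensor is Lorentzian, the product is positive
definite on the normal bundle of $f$, where the second fundamental form
$\II$ takes its values. From now on $h$ is a complete Riemannian metric on
$M$ and $\nabla$ is its connection. Sizes $|\cdot|$ are measured with $h$
and the Euclidean norm of $\R^N$. Products of one-forms are symmetrized,
and $\D X$ is the symmetrized covariant derivative of a one-form $X$ for
the induced metric under consideration.

Apart from the two theorems of \cite{MS} stated above, we use the following
known facts.

\begin{itemize}
\item An open $n$-manifold has the homotopy type of a complex of dimension
at most $n-1$. So, on it, stably isomorphic vector bundles of the same rank
$\geq n$ are isomorphic, and every bundle has a stable inverse of rank
$n-1$. If $n\leq4$, two bundles with the same $w_1$ and $w_2$ are stably
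isomorphic, because $B{\rm Spin}$ is $3$-connected.

\item Every $3$-manifold satisfies Wu's relation $w_2=w_1^2$. On every
orientable $4$-manifold, compact or not, $w_2$ has an integral lift
(Teichner and Vogt, see \cite[\S5.7]{GS}).

\item Gromov's theorem \cite[\S7.2]{EM}: if $M$ is open, any section of an
open, ${\rm Diff}(M)$-invariant subset of the jet space $J^1(M,W)$ is
homotopic, within that subset, to the jet of a map $M\to W$.

\item An open $n$-manifold embeds smoothly in $\R^{2n-1}$ \cite{Hi}.

\item Nash's $C^1$ theorem \cite{Na1}, \cite[\S2.4.9]{PDR}: a strictly short
embedding of a Riemannian $n$-manifold in $\R^q$, $q\geq n+2$, can be
uniformly approximated by $C^1$ isometric embeddings.
\end{itemize}

\begin{lemma}\label{nash}
Let $(M,g_1)$ be an open Riemannian $n$-manifold, with $n\geq2$, and let $q\geq2n$.
There are smooth embeddings $\iota:M\to\R^q$ with $|d\iota^2-g_1|$ smaller
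than any given positive continuous function. If $g_1$ is complete, they can
be chosen proper.
\end{lemma}

\proof Take an embedding $j:M\to\R^{2n-1}$ and a proper smooth function
$r\geq0$. The map $(\chi_1(r)j,\chi_2(r))$ is a strictly short embedding if
$\chi_1>0$, $\chi_2'>0$, and $\chi_1,|\chi_1'|,\chi_2'$ are small and decay
fast enough. If $g_1$ is complete, we can choose $|dr|_{g_1}\leq1/2$ and
$\chi_2(r)=r$, and then the map is proper. Apply Nash's $C^1$ theorem, and
approximate the result by a smooth map in the strong $C^1$ topology. \cvd

\begin{lemma}\label{stab}
For any smooth embedding $f_0:M\to\R^N$ there is a positive continuous
function $r\leq1$ with the following property. If $f$ is smooth,
$|f-f_0|\leq r/4$ and $|df(v)-df_0(v)|\leq\frac12|df_0(v)|$ for all
$v\in TM$, then $f$ is an embedding. It is proper if $f_0$ is.
\end{lemma}

\proof Choose $r$ so that any $x,y$ with $|f_0(x)-f_0(y)|<r(x)$ are joined
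by a curve whose image under $f_0$ has length at most
$\frac32|f_0(x)-f_0(y)|$. Use the bound on $df-df_0$ for such pairs, and
the bound on $f-f_0$ for the remaining ones. In both cases
$|f(x)-f(y)|\geq\frac14|f_0(x)-f_0(y)|$. \cvd

The next notion will replace freeness.

\begin{definition}
Symmetric bilinear forms $q_1,\dots,q_K$ on an $n$-dimensional space $V$
are {\em regular} if, for some $\xi\in V^*$, they span $S^2V^*$ together
with the products $\xi\alpha$, $\alpha\in V^*$.
\end{definition}

This requires $K\geq d_n-n$. To measure regularity, let $q$ be a symmetric
form on $T_xM$ with values in a Euclidean space $E$, and put
\begin{gather*}
T_\xi:T_x^*M\oplus E\to S^2T_x^*M,\qquad
T_\xi(\alpha,\beta)=\xi\alpha+\la q,\beta\ra,\\
\Delta_q(\xi)=\det(T_\xi T_\xi^*),\qquad
\|\Delta_q\|=\max_{|\xi|\leq1}\Delta_q(\xi).
\end{gather*}
In orthonormal bases, $\Delta_q(\xi)$ is the sum of the squares of the
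$d_n\times d_n$ minors of $T_\xi$. It is a polynomial of degree at most $2n$ in
$\xi$, whose coefficients are polynomials in the products
$\la q_{ij},q_{kl}\ra$. The components of $q$ are regular if and only if
$\|\Delta_q\|>0$.

\section{Correction of almost isometric immersions}\label{s3}

In this section $(M,g)$ is a Lorentzian $n$-manifold and $N\geq d_n+1$. The
estimates involve a length $\ell$ and a small parameter $\eps$, both of
which depend on the point.

\begin{definition}\label{tame}
A pair of smooth functions $\ell,\eps:M\to(0,1/2]$ is {\em tame up to order
$J$} if there are constants $A_1,A_2,\dots$, with $A_1=\dots=A_J=1$, such
that:

(a) Normal coordinates for $h$ are defined on each ball $B(x,\ell(x))$. On
this ball, $\ell/\ell(x)$ and the eigenvalues of $(h_{ik})$ lie in
$[1/2,2]$, and $|\partial^jh_{ik}|\leq A_j\ell(x)^{-j}$ for all $j\geq1$.

(b) $|\nabla^j\log\ell|+|\nabla^j\log\eps|+|\nabla^jg|\leq A_j\ell^{-j}$ for
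all $j\geq1$.
\end{definition}

\begin{proposition}\label{corr}
There are integers $P_0,J_0$ and a number $\eps_0>0$, depending only on $n$
and $N$, with the following property. Let $(\ell,\eps)$ be tame up to order
$J_0$, with $\eps\leq\eps_0$, and put
$$ b=\eps^{P_0+2},\qquad \varrho=\ell/b . $$
Assume that $|g|,|g^{-1}|\leq\eps^{-1}$ and that $f_*:M\to\LL^N$ is a smooth
map such that:

(i) $|df_*|\leq\eps^{-1}$, and $|\nabla^jf_*|\leq\eps^{-1}b\,\ell^{1-j}$ for
$2\leq j\leq5P_0$;

(ii) $|g-\la df_*,df_*\ra-b^2\eps^{2P_0}h|\leq b^2\eps^{2P_0+1}$;

(iii) its second fundamental form satisfies
$\|\Delta_{\varrho\II}\|\geq\eps$.

\noindent Then there is a smooth $f:M\to\LL^N$ with $\la df,df\ra=g$,
$|f-f_*|\leq\ell$ and $|df-df_*|\leq b$.
\end{proposition}

\subsection{Some technical elements}\label{s3a}

Each step of the iteration depends on a function $\omega=\eps^a$, where
$a\geq1$ is a real number, and on an integer $P\geq P_0$. Notice that
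$b\geq\omega^{P+2}$. The letters $C,C_0,C_1,C_2,\gamma$ denote {\em
exponents} which depend only on $n$ and $N$. The {\em factors} hidden in
$\lesssim$ may also depend on $P$, on the number of derivatives taken and on
finitely many $A_j$, but not on the point or on $a$. So, any one of these
factors is at most $\omega^{-1}$ once $\sup\omega$ is small, as we shall
assume. For positive functions $m,\lambda$ we write
$$ T=O(m;\lambda)\quad\hbox{if}\quad
|\nabla^jT|\lesssim m\lambda^{-j}\ \hbox{ for every } j\geq0 . $$
Our scales $\lambda$ will be of the form $\ell\omega^k$, $k\geq2$, and our
sizes $m$ will be products of powers of $\ell,\omega,b$. As
$a\omega\leq a2^{-a}\leq1$, tameness shows that $m=O(m;\ell\omega)$, and
that $m$ varies by a bounded factor on balls of radius $\ell\omega$. It also
allows us to replace $\nabla$ by partial derivatives in normal coordinates.
We need four elementary tools.

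\smallskip

{\em (A) Algebraic operations.} Apply a fixed formula, made of sums,
products, quotients and square roots, to quantities which are
$O(\omega^{-C};\lambda)$. Suppose that the denominators and radicands are at
least $\omega^C$ in size. By the chain rule, the result is
$O(\omega^{-C'};\lambda\omega^{C'})$, where $C'$ depends only on $C$ and on
the formula.

\smallskip

{\em (B) Interpolation.} Let $T=O(m;\lambda)$ and $|T|\lesssim m'$, where
$m'\geq m\omega^{k_0}$ and $k_0$ depends only on $P$. Then
$T=O(m';\lambda\omega)$. To see this, use on balls of radius $\lambda\omega$
the inequality
$$ |\partial^jT|\lesssim(\lambda\omega)^{-j}
\bigl(\sup|T|+(\lambda\omega)^k\sup|\partial^kT|\bigr),
\qquad k>\max\{j,k_0\}. $$

{\em (C) Coverings.} For each scale $\lambda$ there are a locally finite
covering by balls $B_\nu=B(x_\nu,\lambda(x_\nu))$, $\nu=1,2,\dots$, each
meeting a bounded number of others, and functions $\chi_\nu=O(1;\lambda)$
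compactly supported in $B_\nu$ with $\sum\chi_\nu^2=1$. This is the usual
construction for a slowly varying radius \cite[\S1.4]{Ho}: take a maximal
disjoint family of proportionally smaller balls and compare volumes.

\smallskip

{\em (D) Directions.} Fix covectors $\zeta_1,\dots,\zeta_{d_n}$ on $\R^n$
whose squares form a basis and add up to the Euclidean metric. For each $L$
there is $c>0$ with the following property. Let $\Delta\neq0$ be a polynomial of
degree at most $2n$, and let at most $L$ covectors $\zeta'$ of length at
most $L$ be given. Then, for some $\Theta\in[1,2]\cdot SO(n)$, one has
$|\Delta|\geq c\max_{|\xi|\leq1}|\Delta(\xi)|$ at all the points
$$ \Theta\zeta_j,\qquad \Theta(\zeta_j+\zeta_k),\qquad
\Theta(\zeta_j-\zeta_k)\ \ (j\neq k),\qquad \Theta\zeta_j\pm\zeta' . $$
Indeed, $\Theta\mapsto\Theta\zeta$ is an open map on the connected group
$\R^+\cdot SO(n)$ when $\zeta\neq0$. So, each of these values of $\Delta$ is
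a non-zero analytic function of $\Theta$, and some $\Theta$ avoids all their
zeros. The constant $c$ is uniform because the set of normalized data
$(\Delta,\zeta')$ is compact.

\subsection{The iteration}\label{s3b}

The coefficients of $\Delta_{\varrho\II}$ are rational functions of $df$ and
$\varrho\nabla^2f$, with powers of $\det\la df,df\ra$ as denominators. So,
there is $C_0$ such that any map $f$ with
\begin{equation}\label{near}
|df-df_*|+\varrho\,|\nabla^2(f-f_*)|\leq\eps^{C_0}
\end{equation}
induces a Lorentzian metric with inverse bounded by $2/\eps$, and satisfies
$\|\Delta_{\varrho\II}\|\geq\eps/2$. We choose $C_0$ so that this remains
true when the right side of (\ref{near}) is doubled.

Call $f$ an {\em $(\omega,P)$-approximation} if
\begin{align}
&|\nabla^jf|\leq(\ell\omega^\gamma)^{1-j}\qquad(2\leq j\leq5P),\label{a1}\\
&|g-\la df,df\ra-b^2\omega^{2P}h|\leq b^2\omega^{2P+1}.\label{a2}
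\end{align}

\begin{lemma}\label{step}
The integers $\gamma$ and $P_0$ can be chosen so that the following holds.
For each $P\geq P_0$ there is $\kappa_P>0$, depending only on $n,N,P$ and
finitely many $A_j$, with this property. Suppose that
$\sup\omega\leq\kappa_P$, that $f$ is an $(\omega,P)$-approximation
satisfying (\ref{near}), and that $P'\in\{P,P+1\}$. Then there is an
$(\omega^{5/4},P')$-approximation $f'$ with
\begin{equation}\label{inc}
|\nabla^j(f'-f)|\leq b\,\ell^{1-j}\,\omega^{P-2\gamma(j+1)}
\qquad(0\leq j\leq P).
\end{equation}
\end{lemma}

\proof We choose, in this order, $C_1$, $C_2$, $\gamma=4C_2+8$ and a large
$P_0$.

\smallskip

{\em Step 1: smoothing.} Use (C) at the scale
$\lambda_0=\ell\omega^{\gamma+1}$. Let $\bar f=\sum\chi_\nu^2f_\nu$, where
$f_\nu$ is the Taylor polynomial of $f$ of degree $5P-1$ in normal
coordinates at $x_\nu$. By (\ref{a1}) and Taylor's formula,
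\begin{equation}\label{sm}
|\nabla^j(\bar f-f)|\lesssim\omega^{5P-j}(\ell\omega^\gamma)^{1-j}
\qquad(0\leq j\leq5P).
\end{equation}
So, $\bar f$ satisfies (\ref{near}) and (\ref{a2}) with the right sides
doubled. Near any point $x$ we have
$f_\nu-f(x)=O(\omega^{-1}\lambda_0;\lambda_0)$ for the relevant $\nu$, whence
$d\bar f=O(\omega^{-1};\lambda_0)$. Put
$$ \delta=b\omega^P,\qquad \delta'=b\omega^{5P'/4},\qquad
H=\delta^{-2}\bigl(g-\la d\bar f,d\bar f\ra-\delta'^2h\bigr). $$
From (B) we get
\begin{equation}\label{bounds}
\varrho\nabla^2\bar f=O(\omega^{-1};\lambda_0\omega),\qquad
H-h=O(\omega;\lambda_0\omega).
\end{equation}
Our aim is to add $\delta^2H$ to the induced metric. In the rest of the
proof, $\II$, $\D$ and the raising of indices $\sharp$ refer to $\bar f$,
while $T_\xi$ and $\Delta$ refer to the form $q=\varrho\II$.

\smallskip

{\em Step 2: phases.} Let $\lambda=\ell\omega^{\gamma+C_1}$ and
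$\mu^{-1}=\ell\omega^{\gamma+C_2}$. Take a new covering $(B_\nu,\chi_\nu)$ at
the scale $\lambda$, and put $\mu_\nu=\mu(x_\nu)$. In normal coordinates at
$x_\nu$, consider the linear functions $\psi_{\nu j}$ with
$$ d\psi_{\nu j}=\mu_\nu\xi_{\nu j},\qquad \xi_{\nu j}=\Theta_\nu\zeta_j . $$
The {\em phases of index $\nu$} are the $\psi_{\nu j}$ and the functions
$\psi_{\nu j}\pm\psi_{\nu'k}$ with $\nu'\leq\nu$ and
$B_\nu\cap B_{\nu'}\neq\emptyset$, except for $\psi_{\nu j}-\psi_{\nu j}$. By
(D), we can choose $\Theta_1,\Theta_2,\dots$ successively so that
$\xi=d\psi/\mu_\nu$ satisfies $\Delta(\xi)\geq\omega^2$ at $x_\nu$, for each
phase $\psi$ of index $\nu$.

By (A) and (\ref{bounds}), all of the following hold if $C_1$ is large,
independently of $\gamma$, $C_2$ and $P$. First, $\Delta(\xi)\geq\omega^3$ on
the whole of $B_\nu$. Second, $T=T_\xi$ and its right inverse
$T^+=T^*(TT^*)^{-1}$ are $O(\omega^{-C_1};\lambda)$. Third, for
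$\xi=\xi_{\nu j}$ there is a section
$(\alpha_{\nu j},\beta_{\nu j})=O(\omega^{-C_1};\lambda)$ of $\ker T$ on
$B_\nu$ with $\la\beta_{\nu j},\beta_{\nu j}\ra=1$. For this last point,
notice that the domain of $T$ has dimension $N>d_n$, and that
$|\alpha|\lesssim\omega^{-C}|\beta|$ on $\ker T$. So, we can take an element
of the kernel at $x_\nu$, extend it with constant components, project it
onto $\ker T$ and normalize.

\smallskip

{\em Step 3: the linearized equation.} The linearization of the induced
metric at $\bar f$ is
$$ {\cal L}V=2\la d\bar f,dV\ra=2\,\D\la d\bar f,V\ra-2\la\II,V\ra . $$
Extend everything complex linearly. For a phase $\psi$ of index $\nu$ and a
pair $u=(\alpha,\beta)$, formed by a one-form and a normal field, put
$$ Z(u)=\frac{d\bar f(\alpha^\sharp)}{2i\mu_\nu}-\frac{\varrho\beta}2,
\qquad Su=\frac{\D\alpha}{i\mu_\nu}. $$
Then ${\cal L}(e^{i\psi}Z(u))=e^{i\psi}(T+S)u$. The operators $S$ and $T^+S$
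map $O(m;\lambda)$ to $O(m\omega^{C_2-C};\lambda)$. Here and below, $C$ does
not depend on $C_2$, and $C_2$ is taken larger than each $C+1$. For
${\cal N}=\sum_{k=0}^{10P}(-T^+S)^k$ the sum $(T+S){\cal N}$ telescopes, and
\begin{equation}\label{lin}
{\cal L}\bigl(e^{i\psi}Z({\cal N}u)\bigr)=e^{i\psi}\bigl(Tu+S(T^+S)^{10P}u\bigr).
\end{equation}
If $u=O(1;\lambda)$, the last term has size $\lesssim b^2\omega^{3P}$. All
these operators are differential, so they do not enlarge supports.

\smallskip

{\em Step 4: the mean term.} A tensor $H'=h+O(\omega;\lambda)$ can be written
on $B_\nu$ as $\sum_j\Gamma_{\nu j}(H')\xi_{\nu j}^2$. The coefficients are
linear in $H'$ and at least $1/8$. With
$a_{\nu j}=\chi_\nu\Gamma_{\nu j}(H')^{1/2}$ we have
$H'=\sum a_{\nu j}^2\xi_{\nu j}^2$. Define
$$ Z_{\nu j}=Z\Bigl({\cal N}\Bigl(-\frac{2\sqrt2\,\delta\,a_{\nu j}}
{\mu_\nu\varrho}\,(\alpha_{\nu j},\beta_{\nu j})\Bigr)\Bigr),\qquad
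W=\sum_{\nu,j}{\rm Re}\,\bigl(e^{i\psi_{\nu j}}Z_{\nu j}\bigr). $$
By (\ref{lin}), $|{\cal L}W|\lesssim b^2\omega^{3P}$. Moreover,
$dW=\sum{\rm Re}\,(e^{i\psi_{\nu j}}Y_{\nu j})$, where
$$ Y_{\nu j}=\sqrt2\,\delta\,\bigl(i\,a_{\nu j}\,\xi_{\nu j}\otimes\beta_{\nu j}
+{\cal R}_{\nu j}a_{\nu j}\bigr). $$
As $(\mu\varrho)^{-1}\leq(\mu\lambda)^{-1}=\omega^{C_2-C_1}$, the linear
differential operator ${\cal R}_{\nu j}$ maps $O(m;\lambda)$ to
$O(m\omega^{C_2-C};\lambda)$. Expanding the square, we find
\begin{equation}\label{sq}
\la dW,dW\ra=\delta^2\bigl(H'+{\cal E}(H')\bigr)
+\sum_\psi{\rm Re}\,\bigl(e^{i\psi}k_\psi\bigr).
\end{equation}
The first term is $\frac12\sum\la Y_{\nu j},\overline{Y_{\nu j}}\ra$. The
sum runs over the phases $\psi_{\nu j}\pm\psi_{\nu'k}$, and
$k_\psi=O(\delta^2\omega^{-C};\lambda)$ is compactly supported in
$B_\nu\cap B_{\nu'}$.

The error ${\cal E}$ is quadratic in the $a_{\nu j}$, and each of its terms
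contains some ${\cal R}_{\nu j}$. Hence ${\cal E}(H')=O(\omega;\lambda)$, and
${\cal E}(H')-{\cal E}(H'')=O(m\omega;\lambda)$ whenever
$H'-H''=O(m;\lambda)$. Put $H_0=H$ and $H_{k+1}=H-{\cal E}(H_k)$, and choose
$H'=H_P$. Then $|H'+{\cal E}(H')-H|\lesssim\omega^P$.

\smallskip

{\em Step 5: the oscillating terms.} Put
$$ V=-\sum_\psi{\rm Re}\,\bigl(e^{i\psi}Z({\cal N}T^+k_\psi)\bigr),\qquad
f'=\bar f+W+V . $$
We have $W=O(\delta\omega^{-C}\mu^{-1};\mu^{-1})$ and
$V=O(\varrho\delta^2\omega^{-C};\mu^{-1})$. Since
$\varrho\delta\mu=\omega^{P-\gamma-C_2}$, the bound for $V$ is smaller than
the bound for $W$ by this factor. By (\ref{lin}), ${\cal L}V$ cancels the
last sum in (\ref{sq}) up to $\lesssim b^2\omega^{3P}$. The only terms not
yet considered are $2\la dW,dV\ra+\la dV,dV\ra$. Therefore
$$ |g-\la df',df'\ra-\delta'^2h|\lesssim b^2\omega^{3P-\gamma-C_2-C}. $$
For large $P_0$ this gives (\ref{a2}) for $(\omega^{5/4},P')$, because
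$\frac54(2P'+1)\leq\frac52P+4$. Next, $df'=O(\omega^{-1};\mu^{-1})$ and
$\frac54\gamma=\gamma+C_2+2$, which gives (\ref{a1}). Finally, (\ref{inc})
follows from (\ref{sm}) and the bounds for $W$ and $V$. Only finitely many
derivatives have been used, so $\kappa_P$ depends on finitely many $A_j$.
\cvd

\noindent {\em Proof of Proposition \ref{corr}.} Take $P_0\geq6\gamma+C_0+1$
in the lemma. Choose $J_0$ so that $\kappa_{P_0}$ depends only on
$A_1,\dots,A_{J_0}$, which equal $1$, and let $\eps_0\leq\kappa_{P_0}$ be
small. The map $f_*$ is an $(\eps,P_0)$-approximation. Apply the lemma
repeatedly, with $\omega_k=\eps^{(5/4)^k}$ at the $k$-th step. Take $P'=P+1$
whenever $\sup\omega_{k+1}\leq\kappa_{P+1}$, and $P'=P$ otherwise.

The sum $\sum_k\omega_k^{P_0-6\gamma}$ is at most a fixed multiple of
$\eps^{C_0+1}$. So, (\ref{inc}) shows that (\ref{near}) is preserved, and it
gives the two stated bounds. As $\sup\omega_k\to0$, the integer $P$ tends to
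infinity. Then (\ref{inc}) gives convergence of all derivatives on compact
sets. By (\ref{a2}), the limit is isometric. \cvd

\section{Oscillations with regular second derivatives}\label{s4}

\subsection{Phase systems}\label{s4a}

Call covectors $\xi_1,\dots,\xi_K$ {\em strongly regular} if the forms
$\xi_1(a\xi_1+a'\xi_2),\ \xi_2^2,\dots,\xi_K^2$ are regular for all
$(a,a')\neq(0,0)$. This is an open condition, and it implies that
$\xi_1^2,\dots,\xi_K^2$ are regular.

\begin{definition}\label{ps}
A {\em phase system} on $M$ consists of a Euclidean vector bundle $F\neq0$
with $TM\oplus F$ stably trivial, and a smooth map
$\Phi=(\varphi_1,\dots,\varphi_K)$ such that
$d\varphi_1^2,\dots,d\varphi_K^2$ are regular at each point. It is of one of
two types.

(I) $\Phi$ may be defined only locally, up to the sign change
$\Phi\mapsto-\Phi$. We put $E=F\oplus\R^K$.

(II) $\Phi$ is globally defined, and $F$ is a Hermitian complex line bundle
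with two sections $z,e$ without common zeros. The covectors $d\varphi_k$ are
strongly regular wherever $e\neq0$. We put $E=F\oplus\R^{K-1}$.

\noindent The {\em dimension} of the system is $n+{\rm rank}\,E$, which is at least
$d_n+1$.
\end{definition}

\begin{lemma}\label{six}
On a four-dimensional space $V$ there are strongly regular sextuples of
covectors. The sextuples whose squares are not regular form an algebraic
set of codimension at least three.
\end{lemma}

\proof We first give a criterion. Suppose that $\xi_2,\xi_3,\xi_4$ span a
hyperplane $\Pi=\{l=0\}$ of $V^*$ which contains none of $\xi_1,\xi_5,\xi_6$,
and that
\begin{equation}\label{three}
2a\xi_1+a'\xi_2,\quad\xi_5,\quad\xi_6
\end{equation}
are independent. We claim that
$\xi_1(a\xi_1+a'\xi_2),\xi_2^2,\dots,\xi_6^2$ are regular. Take a generic
$\xi\in\Pi$, and let $\Sigma$ be a quadratic form on $V^*$ which annihilates
$\xi V^*$ and these six forms. It vanishes on three distinct lines of the
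plane $\Pi/\R\xi$, hence on $\Pi$. So, $\Sigma=ll'$ with $l'(\xi)=0$. The
other three conditions say that $l'$ vanishes on (\ref{three}). These
covectors span a hyperplane different from $\Pi$, which does not contain
$\xi$. Thus $l'=0$, and the claim follows. In particular, generic sextuples
are strongly regular.

Now suppose that a sextuple spans $V^*$ and that all its triples are
independent. Two distinct hyperplanes share at most two of its members. So,
the hyperplanes with more than three members are either a single one with
five, or at most three with four. They contain at most $12$ of the $20$
triples. Any other triple can be used as $\xi_2,\xi_3,\xi_4$ in the
criterion, with $a'=0$, and the six squares are regular.

Therefore the non-regular set, which is algebraic, lies in the union of the
variety of sextuples of rank at most three and the $20$ varieties on which a
given triple is dependent. The first has codimension three. The others are
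irreducible of codimension two, and none of them is contained in the
non-regular set, because the criterion applies to a generic sextuple with
$\xi_2\in{\rm span}(\xi_5,\xi_6)$. \cvd

\begin{proposition}\label{top}
An open manifold $M$ of dimension $n\geq3$ has a phase system of dimension
$d_n+2n-2$. It has one of dimension $d_n+1$ in each of these cases:

(a) $M$ is parallelizable;

(b) $n=3$, or $n=4$ and $w_2(M)=w_1(M)^2$;

(c) $n=4$ and $M$ is orientable.
\end{proposition}

\proof For the first assertion, let $F$ be a stable inverse of $TM$ of rank
$n-1$, let $K=d_{n-1}+n-1$, and choose a hyperplane field on $M$. The squares
of $K$ covectors on an $(n-1)$-dimensional space fail to span only when the
covectors lie on a common quadric cone. This has codimension at least
$K-(d_{n-1}-1)=n$. As $M$ has homotopy dimension at most $n-1$, there are $K$
one-forms whose squares span the symmetric forms on the hyperplane field at
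each point. These squares are regular. Gromov's theorem yields $\Phi$, and we
get a system of type (I).

(a), (b). In case (a), let $L$ be the trivial line bundle. In case (b), let
$L=\det TM$. Comparing $w_1$ and $w_2$, we then see that
$TM\cong3L\oplus\R^{n-3}$ and that $TM\oplus L$ is stably trivial. In both
cases there is an epimorphism $TM\to(n-1)L$. Consider
$W=(\R^{n-1}\times S^n)/\{\pm1\}$, foliated by the images of the spheres. The
epimorphism and a map $M\to\R P^n\subset W$ classifying $L$ give a section
of the set of jets transverse to the foliation. By Gromov's theorem there is
a transverse map $M\to W$. Its first component $(x_1,\dots,x_{n-1})$ is a
submersion, defined up to sign. Take $F=L$ and the $d_{n-1}$ functions $x_i$
and $x_i+x_j$, $i<j$. Their squared differentials are regular, as any
$\xi$ independent of the $dx_i$ shows. This is a system of type (I) and
dimension $n+1+d_{n-1}=d_n+1$.

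(c). Let ${\cal H}$ be the Hopf line bundle on $S^2$, with a section $z_0$
which vanishes at a single point $o$. An integral lift of $w_2(M)$ is
classified by a map to ${\mathbb C}P^\infty$, which can be deformed into the
$3$-skeleton $S^2$. For the resulting map $\pi:M\to S^2$, we have
$T^*M\cong\pi^*(\R^2\oplus{\cal H})$, and $TM\oplus\pi^*{\cal H}$ is stably
trivial. By Lemma \ref{six} and general position, $\R^2\oplus{\cal H}$ has six
sections whose squares are regular everywhere and which are strongly regular
at $o$. Consider this condition on maps $(\Phi,\pi'):M\to\R^6\times S^2$:
$$ \hbox{the $d\varphi_k^2$ are regular, and the $d\varphi_k$ are strongly
regular where $\pi'=o$.} $$
It is open and ${\rm Diff}(M)$-invariant, and the six sections give a formal
solution over $\pi$. So, there is a true solution with $\pi'$ homotopic to
$\pi$. Put $F=\pi'^*{\cal H}$ and $z=\pi'^*z_0$. Since $F$ is trivial near
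$\pi'^{-1}(o)$, it has a section $e$ which has no zeros on that set and
vanishes outside the open set of strong regularity. This is a system of type
(II) and dimension $4+2+5=11$. \cvd

\subsection{Construction of the oscillation}\label{s4b}

Fix a phase system. A {\em profile of degree $k$} with values in a vector
bundle over $M$ is a smooth function $w(x,\sigma,\theta)$ with values in the
fiber at $x$. It is defined for $\sigma\geq1$ and $\theta\in\R^K$, is
$2\pi$-periodic in each $\theta_j$, and satisfies
\begin{equation}\label{deg}
w(x,\sigma+1,\theta)=2^{-k}\,w(x,\sigma,2\theta).
\end{equation}
Its wavelength is of order $2^{-\sigma}$. By (\ref{deg}), any derivative of
$w$ containing $j$ differentiations in $\theta$ is bounded by
$2^{(j-k)\sigma}$ times a locally bounded function of $x$. Profiles may also
depend smoothly on a parameter $s\in[0,s_0(x)]$, where $s_0$ is a positive
continuous function which we may reduce. In this subsection, $O(s^m)$ means
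$s^m$ times a profile, and $d$, $\partial$ and primes act on $\theta$ only.

We write $[\,\cdot\,]$ for the mean in $\theta$, and $[\,\cdot\,]_1$ for the
mean in $\theta_1$. Primitives of periodic functions of mean zero are taken
with mean zero. Means preserve the degree, primitives raise it by one, and
derivatives lower it by one. The function $2^\sigma$ has degree $-1$.

A profile $w$ of degree one is {\em flat to order $m$} if
\begin{equation}\label{flat}
|dw|^2+2\sum_kd\theta_k\,dX_k=Q+O(s^m),
\end{equation}
where the $X_k$ are real profiles of degree one, and $Q$ is a quadratic form
on $\R^K$ whose coefficients have degree zero and do not depend on $\theta$.

\begin{proposition}\label{pattern}
For each $m$ there is an $E$-valued profile $w$ of degree one, flat to order
$m$, with the following property. For all $x,\sigma,\theta,s$, the $E_x$-valued
form $q=2^{-\sigma}\partial^2w(d\Phi,d\Phi)$ on $T_xM$ satisfies
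\begin{equation}\label{reg}
\|\Delta_q\|\geq c_0(x)\,s^{K(K-1)},
\end{equation}
where $c_0$ is positive and continuous. For type (I), $w$ is even and the
$X_k$ are odd under $\theta\mapsto-\theta$.
\end{proposition}

\proof {\em Step 1: a curve without inflections.} Fix
$\zeta\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\zeta(\sigma-k)^2=1$, and
finitely many sections $v_1,v_2,\dots$ of $F$ with $\sum|v_j|^2=2$. In one
variable $t$, put
$$ \alpha(t)=\sum_{k,j}\zeta(\sigma-k)\,v_j\cos\bigl((2j-1)2^kt\bigr). $$
This is an even profile of degree zero. Its frequencies are distinct, so
$[\alpha]=0$ and $[\,|\alpha|^2]=1$. Let $c(t)\in F\oplus\R$ be the even
profile of degree one and mean zero with
$$ c''=2^\sigma\bigl(\alpha,\ |\alpha|^2-1\bigr). $$
Then $c''$ never vanishes, and $\nn=c''/|c''|$ is never equal to $(0,1)$. Let
$B(0):F\to\nn(0)^\perp$ be the restriction of the reflection which exchanges
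$(0,1)$ and $\nn(0)$. Solving $B'=-\nn\,\la\nn',B\,\cdot\,\ra$, we get
isometries $B(t):F\to\nn(t)^\perp$ with
$$ B'(t)y=(\lambda(t)y)\,c''(t),\qquad\lambda(t)\in F^* . $$
As $\nn$ is even, so is $B$. Thus $B(\pi)=B(-\pi)$, and $B$ is periodic. Both
$B$ and $\lambda$ are profiles of degree zero, and $\lambda$ is odd.

\smallskip

{\em Step 2: adding one phase and one dimension.} Let $w=(y,y_*)$, with
values in $F\oplus\R^j$, be flat to order $m$. For small $s$, the equation
$\vartheta=\theta_k+s\lambda(\vartheta)y$ has a unique solution $\vartheta$,
and $\vartheta-\theta_k$ is a profile of degree one. Define a profile of
degree one with values in $F\oplus\R\oplus\R^j$ by
$$ \tilde w=\bigl(c(\vartheta)+(\theta_k-\vartheta)c'(\vartheta)
+sB(\vartheta)y,\ \ sy_*\bigr). $$
Geometrically, $sw$ is wrapped on a developable hypersurface along the graph
of $c$. On differentiating, the terms in $d\vartheta$ cancel. Evaluating
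$c,B,\lambda$ at $\vartheta$, we get
\begin{align}
d\tilde w&=\bigl(c'\,d\theta_k+sB\,dy,\ \ s\,dy_*\bigr),\nonumber\\
\partial^2\tilde w&=\bigl((1-s\lambda'y)\,c''\,d\vartheta^2+sB\,\partial^2y,
\ \ s\,\partial^2y_*\bigr),\label{hess}
\end{align}
where we have used $d\theta_k+s\lambda\,dy=(1-s\lambda'y)\,d\vartheta$. Hence
$$ |d\tilde w|^2=s^2|dw|^2+2\,d\theta_k\,\beta,\qquad
\beta=\tfrac12|c'|^2d\theta_k+s\la c',B\,dy\ra . $$
The one-form $\beta$ is closed, since
$d\beta=\la c',c''\ra\,d\vartheta\wedge(d\theta_k+s\lambda\,dy)=0$. So, it is
a constant form plus the differential of a profile of degree one, and
$\tilde w$ is flat to order $m$. If $w$ is even, so is $\tilde w$, and the
primitive of $\beta-[\beta]$ is odd.

By (\ref{hess}), in a suitable orthonormal basis the components of
$\partial^2\tilde w$ are those of $s\,\partial^2w$, together with one new form
$|c''(\theta_k)|\,d\theta_k^2+O(s)$.

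For type (I), start with the zero profile in $F$ and apply this step for
$k=1,\dots,K$.

\smallskip

{\em Step 3: the first two phases in type (II).} We need two forms using
only $F\oplus\R$. A curve in $F$ without inflections would give a nowhere
vanishing section of $F$, which may not exist. Near the zeros of $z$ we shall
use a mixed derivative instead.

Put $a(t)=\sqrt2\sum_k\zeta(\sigma-k)\cos(2^kt)$ and $A=a+i(a^2-1)$. The
complex function $A$ is even, has mean zero, and $|A|\geq1/2$. Let $\hat A$
be $2^\sigma$ times its primitive, which is odd. For a constant $R\geq1$,
define profiles of degree zero by
$$ V=z\,\hat A(\theta_1)+e\,\bigl(A(\theta_1)\hat A(\theta_2)+R\,a(5\theta_1)\bigr),
\qquad \varpi=[\,|V|^2]_1^{1/2},\qquad U=V/\varpi . $$
At most two consecutive values of $k$ occur in $a$. So, the frequencies of
$a(5t)$ are larger than those of $A$, and the three functions
$\hat A(t),A(t),a(5t)$ are orthogonal. Thus
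$$ \varpi^2=|z|^2\,[\,|\hat A|^2]
+|e|^2\bigl([\,|A|^2]\,|\hat A(\theta_2)|^2+R^2\bigr)>0 . $$
It follows that $\varpi\geq R|e|$, $|V|\leq c_1\varpi$ and
$|\partial_2\varpi|\leq c_12^\sigma|e|^2/\varpi$, with $c_1$ depending only on
$\zeta$. In the identity
$$ \varpi\,\partial_2U=2^\sigma e\,A(\theta_1)A(\theta_2)-V\,\partial_2\varpi/\varpi, $$
the last term is at most $c_1^22^\sigma|e|/R$. Fix $R>4c_1^2$. Then
\begin{equation}\label{mixed}
\partial_2U\neq0\ \hbox{ where } e\neq0;\qquad
\partial_2U=0,\ \ \partial_1U\neq0\ \hbox{ where } e=0 .
\end{equation}
Moreover, $[U]_1=0$ and $[\,|U|^2]_1=1$. Let $y$ be the primitive of $U$ in
$\theta_1$.

The profile $y$ need not be flat, but its defect can be absorbed by a
displacement along $\nn$. Evaluate $c,B,\nn$ at $\theta_2$. For a real profile
$\rho(\theta_1,\theta_2)$ of degree one, put
$$ w=c+su,\qquad u=\bigl(1-s^2[(\partial_1\rho)^2]_1\bigr)^{1/2}By+s\rho\,\nn . $$
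Then
\begin{equation}\label{block}
|dw|^2=|c'|^2d\theta_2^2+2s\,d\theta_2\,d\la c',u\ra
+s^2\bigl(|du|^2-2|c''|\rho\,d\theta_2^2\bigr).
\end{equation}
The tensor $G=|du|^2$ satisfies $[G_{11}]_1=1$. So, we can find periodic
functions $Y_1,Y_2$, by successive primitives, such that
$$ 2\partial_1Y_1=G_{11}-1,\qquad \partial_2[Y_1]_1=[G_{12}]_1-[G_{12}],\qquad
\partial_1Y_2=G_{12}-[G_{12}]-\partial_2Y_1 . $$
With $\Psi=G_{22}-2\partial_2Y_2$, this means that
$$ G=d\theta_1^2+2[G_{12}]\,d\theta_1d\theta_2+2\,d\theta_1dY_1+2\,d\theta_2dY_2
+\Psi\,d\theta_2^2 . $$
By (\ref{block}), $w$ is flat to order $m$ as soon as
$2|c''|\rho=\Psi+O(s^m)$. Now, $\Psi$ depends on $\rho$ only through $s\rho$.
So, the iterates $\rho_0=0$, $\rho_{j+1}=\Psi(s\rho_j)/(2|c''|)$ satisfy
$\rho_{j+1}-\rho_j=O(s^j)$, and we take $\rho=\rho_m$.

Since $u=By+O(s)$ and $B'$ takes values in $\R\nn$, for $v\in F$ we have
\begin{gather*}
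\la\partial^2w,\nn\ra=|c''|\,d\theta_2^2+O(s),\\
\la\partial^2w,Bv\ra=s\bigl(\la\partial_1U,v\ra\,d\theta_1^2
+2\la\partial_2U,v\ra\,d\theta_1d\theta_2
+\la\partial_2^2(By),Bv\ra\,d\theta_2^2+O(s)\bigr).
\end{gather*}
Now apply Step 2 for $k=3,\dots,K$. The result takes values in
$F\oplus\R^{K-1}=E$.

\smallskip

{\em Step 4: regularity.} For both types, at each $(x,\sigma,\theta)$ there are
$K$ orthonormal vectors of $E_x$ along which $q$ has components
$s^{K-k}(q_k+O(s))$, $k=1,\dots,K$. Each $q_k$ is a positive multiple of
$d\varphi_k^2$, except for $q_1$ in type (II). In that case, by
(\ref{mixed}), a suitable unit vector $v$ gives
$$ q_1\equiv d\varphi_1(a_1\,d\varphi_1+a_2\,d\varphi_2)\pmod{d\varphi_2^2}, $$
where $(a_1,a_2)\neq(0,0)$, and $a_2=0$ if $e(x)=0$. So, $q_1,\dots,q_K$ are
regular by Definition \ref{ps}. Thus, for some $|\xi|\leq1$, one of the
$d_n\times d_n$ minors of $T_\xi$ is at least a positive multiple of
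$s^{K(K-1)/2}$ in absolute value. This holds uniformly near the given point,
for small $s$. By (\ref{deg}) and periodicity, it suffices to consider
$(\sigma,\theta)$ in a compact set, and (\ref{reg}) follows. \cvd

\section{Construction of the embedding}\label{s5}

\begin{proposition}\label{main}
Let $(M,g)$ be a Lorentzian manifold of dimension $n\geq3$ with a steep
temporal function and a phase system of dimension $N$. Then it has a smooth
isometric embedding in $\LL^N$. This embedding can be chosen proper if $(M,g)$
has a proper smooth isometric embedding in some Minkowski spacetime.
\end{proposition}

\proof Let $\tau$ be twice a steep temporal function. Then $g+d\tau^2$ is
Riemannian, and $M$ is open because $\tau$ has no critical points. If
$(\tau_0,\iota_0)$ is a proper isometric embedding, we take $\tau=2\tau_0$, so
that $g+d\tau^2=d\iota_0^2+3\,d\tau_0^2$ is complete.

Let $P_0,J_0,\eps_0$ be as in Proposition \ref{corr}. Let $w,X_k,Q$ be given by
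Proposition \ref{pattern} for $m=K^2(2P_0+2)$. We shall choose a function $s$,
an embedding $f_0$ and a wavelength $\ell$, in this order.

\smallskip

{\em Step 1: the first approximation.} Let $\psi_1,\dots,\psi_J$ be the linear
functions $\theta_i$ and $\theta_i+\theta_k$, $i<k$. The forms $d\psi_j^2$ are a
basis of the quadratic forms on $\R^K$, and $Q$ is periodic in $\sigma$. So, for
a large smooth function $\kappa(x)$, independent of $\sigma$ and $s$, we can
write
\begin{equation}\label{q0}
Q+\sum_ja_j^2\,d\psi_j^2=\kappa\sum_jd\psi_j^2 ,
\end{equation}
with positive profiles $a_j$ of degree zero which do not depend on $\theta$. Let
$Q_0$ be the pullback of the right side by $\Phi$.

Let $s:M\to(0,1/2]$ be a small smooth function, and put $\eps=s^{K^2}$ and
$b=\eps^{P_0+2}$. We require that $s\leq s_0$, that $\eps\leq\eps_0$, and that
$$ g_1:=g+d\tau^2-b^2Q_0-b^2\eps^{2P_0}h\geq\tfrac12(g+d\tau^2). $$
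Finitely many further upper bounds for $s$ appear in Step 4. As
$N-1\geq d_n\geq2n$, Lemma \ref{nash} applied to $g_1$ gives an embedding
$f_0=(\tau,\iota):M\to\LL^N$ whose induced metric $g_0$ satisfies
\begin{equation}\label{g0}
|g-g_0-b^2Q_0-b^2\eps^{2P_0}h|\leq b^2\eps^{2P_0+2}.
\end{equation}
This embedding is proper in the complete case. For small $s$, the metric $g_0$ is
Lorentzian. The normal bundle of $f_0$ and the bundle $E$ are stable inverses of
$TM$ of the same rank $N-n\geq n$. So, we can identify them isometrically.

From now on, $O(1)$ denotes a quantity bounded by a locally bounded function on
$M$ which {\em does not depend on the choices of $s$, $f_0$ and $\ell$}. By
(\ref{g0}), $df_0$ and $g_0^{-1}$ are $O(1)$, and hence so is the normal part
$e_0^\perp$ of the unit time vector $e_0$. For a normal vector $v$, the
Cauchy--Schwarz inequality in the normal space gives
$$ |v|^2=\la v,v\ra+2\la v,e_0^\perp\ra^2\leq O(1)\la v,v\ra . $$

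{\em Step 2: the wavelength.} Fix a locally finite partition of unity
$\{\chi_i\}$ with compact supports. For constants $0<t_i\leq1/(J+1)$, put
$$ \sigma=\Bigl(\sum_it_i\chi_i\Bigr)^{-1},\qquad\ell=2^{-\sigma}. $$
In this way, $\ell$ can be made smaller than any given positive continuous
function. Whatever the $t_i$ are, the derivatives of $1/\sigma$ are $O(1)$, so
that $|\nabla^j\sigma|\leq O(1)\sigma^{j+1}$.

Write $o(1)$ for a quantity bounded by a positive power of $\ell$ times a locally
bounded function, which may depend on $s$ and $f_0$ but not on the $t_i$. For each
$j\geq1$, the quantities to be bounded by $A_j\ell^{-j}$ in Definition \ref{tame}
are $o(1)\ell^{-j}$. So, if $\ell$ is small enough, the conditions of order
$j\leq J_0$ hold everywhere with constant $1$, and each of the others holds with
constant $1$ outside a compact set. The remaining conditions in Definition
\ref{tame}(a) hold too. Thus $(\ell,\eps)$ is tame up to order $J_0$.

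\smallskip

{\em Step 3: the oscillation.} Evaluate the profiles $w,X_k,Q,a_j$ at $s=s(x)$,
$\sigma=\sigma(x)$ and $\theta=\Phi(x)$. When they are differentiated on $M$, a
derivative in $\theta$ costs a factor $\ell^{-1}$, while the others cost only
powers of $\sigma=\log_2(1/\ell)$. So, by (\ref{flat}), the normal field $w$
satisfies
$$ |\nabla^\perp w|^2+2\,\D\Bigl(\sum_kX_k\,d\varphi_k\Bigr)=\Phi^*Q+O(s^m)+o(1), $$
where $\nabla^\perp$ and $\D$ refer to $f_0$, and the square is taken with
$\la\cdot,\cdot\ra$.

The form $Q$ depends on $\sigma$, which was chosen after $f_0$. We complete it to
$Q_0$ by slower oscillations. Let $\nu$ be a unit section of the trivial summand
of $E$, and put
$$ p(\sigma,t)=\sqrt2\sum_k\zeta(\sigma-k)\,2^{-k}\cos(2^kt),\qquad
\Omega_j=a_j\,p\Bigl(\frac{j\sigma}{J+1},\ \psi_j\circ\Phi\Bigr)\,\nu $$
for $1\leq j\leq J$. Put also $\Omega_{J+1}=w$. The field $\Omega_j$ has size and
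wavelength $\ell_j=\ell^{j/(J+1)}$. Since $[p'^2]=1$, the function $1-p'^2$ has a
periodic primitive $\hat p$. Evaluating it at the same arguments as $p$, we get
$$ |\nabla^\perp\Omega_j|^2+\D\bigl(a_j^2\,\hat p\ \Phi^*d\psi_j\bigr)
=a_j^2\,\Phi^*d\psi_j^2+o(1)\qquad(j\leq J). $$
For $j<k$, the Leibniz rule and $\ell_k/\ell_j=o(1)$ give
$$ \la\nabla^\perp\Omega_j,\nabla^\perp\Omega_k\ra
=\D\la\nabla^\perp\Omega_j,\Omega_k\ra+o(1). $$
Add these identities and use (\ref{q0}). For $\Omega=\sum_j\Omega_j$ we obtain a
one-form $X$ such that
\begin{gather}
|\nabla^\perp\Omega|^2+2\,\D X=Q_0+O(s^m)+o(1),\label{o1}\\
|\nabla^j\Omega|+|\nabla^jX|\leq(O(1)+o(1))\,\ell^{1-j}\quad(j\geq0),\qquad
\ell\,\nabla^2\Omega=q+o(1),\label{o2}
\end{gather}
where $q$ is the form in Proposition \ref{pattern}. In type (I), $w$ and $p$ are
even while $X_k$ and $\hat p$ are odd. So, $\Omega$ and $X$ do not depend on the
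sign of $\Phi$, and they are globally defined.

\smallskip

{\em Step 4: conclusion.} Put
$$ f_*=f_0+b\,\Omega+b^2\,df_0(X^\sharp). $$
As $\Omega$ and $X$ are $o(1)$, we have
$df_*=df_0+b\nabla^\perp\Omega+b^2df_0(\nabla X^\sharp)+o(1)$. From (\ref{g0}) and
(\ref{o1}),
$$ |g-\la df_*,df_*\ra-b^2\eps^{2P_0}h|\leq b^2\,O(\eps^{2P_0+2}+s^m+b^2)+o(1)
=b^2\,O(\eps^{2P_0+2})+o(1). $$
From (\ref{o2}),
$$ df_*=df_0+O(b)+o(1),\qquad
|\nabla^jf_*|\leq(O(b)+o(1))\,\ell^{1-j}\quad(j\geq2), $$
and $\varrho\nabla^2f_*=q+O(b)+o(1)$, where $\varrho=\ell/b$. The form $q$ is
normal to $f_0$, and the normal projections of $f_0$ and $f_*$ differ by
$O(b)+o(1)$. So, the second fundamental form of $f_*$ satisfies
$\varrho\II=q+O(b)+o(1)$. By (\ref{reg}),
$$ \|\Delta_{\varrho\II}\|\geq c_0\,s^{K(K-1)}-O(b)-o(1). $$
The bounds in the terms $O(\cdot)$ do not depend on $s$, $f_0$ or $\ell$. Hence $s$
can be chosen, at the start, so small that all the hypotheses of Proposition
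\ref{corr} hold with a factor two to spare when the terms $o(1)$ are omitted. Then
we choose $f_0$. Finally, we choose $\ell$ so small that the hypotheses hold with
these terms included.

We obtain a smooth $f$ with $\la df,df\ra=g$, $f=f_0+o(1)$ and
$df=df_0+O(b)+o(1)$. For small $s$,
$$ |df_0(v)|^2=(g_0+2\,d\tau^2)(v,v)\geq\tfrac14(g+d\tau^2)(v,v). $$
So, Lemma \ref{stab} applies if $s$, and afterwards $\ell$, are small enough. Thus
$f$ is an embedding, and it is proper if $f_0$ is. \cvd

\noindent {\em Proof of Theorems \ref{t1} and \ref{t2}.} A manifold with a steep
temporal function is open, so Theorem \ref{t2} follows from Propositions \ref{top}
and \ref{main}.

In Theorem \ref{t1}, (iii) trivially implies (i), and (i) implies (ii) by
\cite[Th.~1.1]{MS}. Assume (ii). If $M$ is orientable, Proposition \ref{top}(c)
gives a phase system of dimension $11$. If $M$ is globally hyperbolic, it is
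diffeomorphic to $\R\times S$ for a $3$-manifold $S$ \cite[Th.~1.2]{MS}. Then
$w_2(M)=w_1(M)^2$, and Proposition \ref{top}(b) gives such a system. In both cases
Proposition \ref{main} yields (iii) and the assertion on properness. \cvd

\section{Appendix}

We recall why $N\geq d_n$ is necessary (compare \cite{GR}). The $r$-jets at the
origin of Lorentzian metrics on $\R^n$ form an open subset of a vector space of
dimension $d_n\binom{n+r}{n}$. Those induced by maps to $\LL^N$ lie in the image of
a polynomial map defined on a space of dimension $N\binom{n+r+1}{n}$. If $N<d_n$,
the second dimension is the smaller one for large $r$, and the image has measure
zero. Choose a polynomial metric whose jet is not in the image, and restrict it to
a globally hyperbolic neighborhood of the origin. This spacetime is parallelizable
and has no smooth isometric immersion in $\LL^N$. Since globally hyperbolic
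spacetimes satisfy condition (ii) of Theorem \ref{t1}, Corollary \ref{c1} follows.

Two questions are left open.

(A) Can $11$ be replaced by $10$? Our proof uses the extra dimension twice. It
provides the kernel of $T_\xi$ in Lemma \ref{step}, and it leaves room for the
curve $c$ to close up without inflections in Proposition \ref{pattern}.

(B) Does $N=d_n+1$ suffice for every $n$-dimensional spacetime with a steep temporal
function? We have not proved this for non-parallelizable manifolds of dimension
$n\geq5$, nor for non-orientable four-manifolds with $w_2\neq w_1^2$. The latter are
never globally hyperbolic, and Theorem \ref{t2} places them in $\LL^{16}$.

\begin{thebibliography}{99}

\bibitem{Cl} C.J.S. Clarke, On the global isometric embedding of pseudo-Riemannian
manifolds, {\em Proc. Roy. Soc. London Ser. A} {\bf 314} (1970) 417--428.

\bibitem{EM} Y. Eliashberg, N. Mishachev, {\em Introduction to the $h$-principle},
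Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{Fr} A. Friedman, Local isometric imbedding of Riemannian manifolds with
indefinite metrics, {\em J. Math. Mech.} {\bf 10} (1961) 625--649.

\bibitem{GS} R.E. Gompf, A.I. Stipsicz, {\em $4$-manifolds and Kirby calculus},
Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{Gr} R.E. Greene, Isometric embeddings of Riemannian and pseudo-Riemannian
manifolds, {\em Mem. Amer. Math. Soc.} {\bf 97} (1970).

\bibitem{PDR} M. Gromov, {\em Partial differential relations}, Springer, 1986.

\bibitem{G17} M. Gromov, Geometric, algebraic, and analytic descendants of Nash
isometric embedding theorems, {\em Bull. Amer. Math. Soc.} {\bf 54} (2017) 173--245.

\bibitem{GR} M. Gromov, V.A. Rokhlin, Embeddings and immersions in Riemannian
geometry, {\em Uspekhi Mat. Nauk} {\bf 25}:5 (1970) 3--62.

\bibitem{Gm} F. Guimar\~aes, A proper real analytic isometric embedding of
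${\mathbb H}^2$ into $\R^4$ and smooth isometric immersions of ${\mathbb H}^n$ into
$\R^{2n}$, arXiv:2612.45043.

\bibitem{Gu} M. G\"unther, Isometric embeddings of Riemannian manifolds, {\em Proc.
Int. Congress Math. (Kyoto, 1990)}, 1137--1143.

\bibitem{Hi} M.W. Hirsch, On imbedding differentiable manifolds in Euclidean space,
{\em Ann. of Math.} {\bf 73} (1961) 566--571.

\bibitem{Ho} L. H\"ormander, {\em The analysis of linear partial differential
operators I}, Springer, 1983.

\bibitem{Ka} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a
metric of low regularity, {\em Ark. Mat.} {\bf 16} (1978) 29--50.

\bibitem{LP} M. Lewicka, M.R. Pakzad, Convex integration for the Monge--Amp\`ere
equation in two dimensions, {\em Anal. PDE} {\bf 10} (2017) 695--727.

\bibitem{Lo} Z. Long, Smooth local isometric embeddings in dimension four,
arXiv:2611.10598.

\bibitem{Mi1} E. Minguzzi, Causality theory for closed cone structures with
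applications, {\em Rev. Math. Phys.} {\bf 31} (2019) 1930001.

\bibitem{Mi2} E. Minguzzi, Lorentzian manifolds properly isometrically embeddable in
Minkowski spacetime, arXiv:2303.05941.

\bibitem{MS} O. M\"uller, M. S\'anchez, Lorentzian manifolds isometrically embeddable
in $\LL^N$, {\em Trans. Amer. Math. Soc.} {\bf 363} (2011) 5367--5379.

\bibitem{Na1} J. Nash, $C^1$ isometric imbeddings, {\em Ann. of Math.} {\bf 60}
(1954) 383--396.

\bibitem{Na} J. Nash, The imbedding problem for Riemannian manifolds, {\em Ann. of
Math.} {\bf 63} (1956) 20--63.

\bibitem{OA} OpenAI, Smooth isometric immersions of closed surfaces into Euclidean
four-space, preprint (September 2026), github.com/openai/math.

\bibitem{Wi} S. Willison, A re-examination of the isometric embedding approach to
General Relativity, arXiv:1311.6203.

\end{thebibliography}

\end{document}
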